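\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\f}{\mathcal{F}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}

\begin{document}

\title{Magnetic monopoles of infinite charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Donaldson, Hurtubise and Jarvis classified monopoles of finite charge on $\br^3$ by rational maps. We classify all monopoles on $\br^3$ with bounded Higgs field, for any compact connected group and with no condition on the energy or the asymptotics. For $SU(2)$ we also classify the monopoles with slowly varying Higgs field, and prove that every meromorphic function on $\bc$ is the scattering map of a monopole of polynomial growth, unique up to dilation.
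\end{abstract}

\maketitle

\section{Introduction}

Let $G\subset U(N)$ be a compact connected Lie group with Lie algebra ${\bf g}$. A monopole on $\br^3$ consists of a $G$-connection $A$ and a ${\bf g}$-valued Higgs field $\Phi$, both smooth, which solve the Bogomolny equation
\begin{equation}\label{eq:bog}
d^A\Phi=*F_A.
\end{equation}
For $G=U(1)$ the Higgs field is a harmonic function, so it is constant if it is bounded. For non-abelian $G$ there are many solutions with bounded Higgs field. Those satisfying the usual asymptotic conditions have finite charge and energy, and they correspond to rational maps \cite{DonNah,HurCla,JarRat}. In this paper we find what replaces rational maps when the asymptotic conditions are dropped.

We consider {\em framed} monopoles, meaning that gauge transformations equal $I$ at the origin. Write $x=rz$ with $z\in S^2=\bp^1$, and put $\phi=i\Phi$. A monopole pulls back to $S^2\times[0,\infty)$, with trivial connection on the boundary, and (\ref{eq:bog}) becomes
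\begin{equation}\label{eq:polar}
[\bar\partial_A,\nabla_r-\phi]=0,\qquad K=r^2\nabla_r\phi .
\end{equation}
Here $\bar\partial_A$ and $K=i*F_A$ are taken along the unit sphere $S^2\times\{r\}$. Let $g$ be the $G^c$-valued solution of the scattering equation
\begin{equation}\label{eq:scat}
(\nabla_r-\phi)g=0,\qquad g|_{r=0}=I.
\end{equation}
On the product of a surface and a finite interval, Kapustin and Witten \cite{KWiEle} used this equation to associate Hecke modifications to singular monopoles, and Norbury \cite{NorMag} proved that the correspondence is bijective. On the half-line, with no singularities, the data is the behaviour of $g$ as $r\to\infty$. We will see that it is a map from $S^2$ to a flag manifold which in general is only measurable. The problem is to say which maps occur.

For lines $\ell,\ell'$ spanned by unit vectors $p,p'$ put $\chi(\ell,\ell')=|p\wedge p'|$ and $|g\ell|=|gp|$. We identify maps that agree almost everywhere.

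\begin{defn}
A measurable map $\ell$ from $S^2$ to a complex projective space is approximable at the rate $(t_n)_{n\geq1}$, where $t_n>0$, if there are rational maps $\ell_n$ of degree at most $n$ such that
\[ e^{t_n}\chi(\ell,\ell_n)\to0\quad\text{in measure.}\]
The Gonchar class $\cg$ consists of the maps to $\bp^1$ approximable at a rate with $t_n/n\to\infty$. The class $\cb$ consists of the maps to $\bc\subset\bp^1$ approximable at a rate with $\sum 1/t_n<\infty$.
\end{defn}

Lemma~\ref{th:field} shows that $\cb$ is a field and that $\bc(z)\subset\cb\subset\cg$. An adjoint orbit $O\subset i{\bf g}$ is a projective variety $G^c/P$, embedded as in Section~\ref{sec:defn}. Its set of $\cb$-points $O(\cb)$ consists of the maps $S^2\to O$ with homogeneous coordinates in $\cb$. Jarvis \cite{JarRat} identified the monopoles of finite charge and mass $O$ with $O(\bc(z))$. Our first theorem says that to obtain all monopoles with bounded Higgs field one changes the field.

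\begin{theorem}\label{th:bounded}
For a monopole on $\br^3$ with bounded Higgs field the limit
\[ f(z)=\lim_{r\to\infty}\frac1{2r}\log(g^*g)(rz)\]
exists for almost every $z$. The map $\f:(A,\Phi)\mapsto f$ is a bijection from the framed $G$-monopoles with bounded Higgs field to the disjoint union of the sets $O(\cb)$ over all adjoint orbits $O\subset i{\bf g}$.
\end{theorem}

For $G=SU(2)$ we can allow the Higgs field to grow. Call a measurable map $\ell:S^2\to\bp^1$ the {\em Jarvis map} of a monopole if $|g(rz)\ell(z)|\to0$ in measure as $r\to\infty$. There is at most one such map, because $\det g=1$ gives
\begin{equation}\label{eq:wedge}
\chi(\ell,\ell')\leq|g\ell|\,|g\ell'|.
\end{equation}
Dilations of $\br^3$ act on monopoles, replacing $\Phi(x)$ by $\lambda\Phi(\lambda x)$ and $g(x)$ by $g(\lambda x)$. They preserve the Jarvis map.

\begin{theorem}\label{th:mero}
Every $\ell\in\cg$ is the Jarvis map of a framed $SU(2)$-monopole on $\br^3$ whose Higgs field has polynomial growth. This monopole is unique up to dilation. Its Higgs field is bounded if and only if $\ell\in\bp^1(\cb)$.
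\end{theorem}

Theorem~\ref{th:mero} rests on a second classification. Let $M(r)=\max_{|x|\leq r}\|\Phi(x)\|$, using the operator norm. Call a monopole with $\Phi\not\equiv0$ {\em slow} if $M(2r)/M(r)\to1$ as $r\to\infty$.

\begin{defn}
For two sequences of measurable maps from $S^2$ to a projective space write $\ell_j\sim\ell_j'$ if, for some $c>0$, we have $\chi(\ell_j,\ell_j')\leq\exp(-c2^j)$ outside sets whose measure tends to zero. A sequence of rational maps is rapid if $\deg\gamma_j=o(2^j)$ and $\gamma_j\sim\gamma_{j+1}$. Let $\cR$ be the set of rapid sequences of maps to $\bp^1$, modulo $\sim$.
\end{defn}

\begin{theorem}\label{th:slow}
Radial scattering defines a bijection $\f$ from the slow framed $SU(2)$-monopoles, modulo dilation, to $\cR$.
\end{theorem}

Here are some examples. If $|c_n|\leq\exp(-n^{1+\epsilon})$ then $\sum c_n/(z-z_n)$ lies in $\cb$, as one sees by estimating its tails in $L^1(S^2)$. So it is the Jarvis map of a monopole with bounded Higgs field, even if the poles $z_n$ are dense. The rate $t_n$ plays the role of the distance to the $n$th constituent monopole, and Corollary~\ref{th:energy} gives a precise statement of this kind. By the theorem of Nuttall and Pommerenke \cite{PomPad}, $\cg$ contains every function meromorphic outside a compact set of logarithmic capacity zero. Thus Theorem~\ref{th:mero} applies to $e^z$, to the Weierstrass function and to every other meromorphic function on $\bc$. The periodic monopoles of Cherkis and Kapustin \cite{CKaNah} have logarithmic growth, so they lift to slow monopoles on $\br^3$.

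The proofs have three parts. First, on a well chosen sphere of each large size, we find a holomorphic line subbundle whose degree is bounded linearly by the oscillation of the eigenvalues of $\phi$. Linearity gives the exact condition $\sum1/t_n<\infty$, and it holds for any symmetry breaking. Second, we construct monopoles as limits of solutions of Dirichlet problems, where a convexity inequality prevents loss of mass. Third, we prove uniqueness. For a bounded Higgs field this is the maximum principle. For slow monopoles we show that the distance between two solutions is modelled on the absolute value of a harmonic function, whose constant term can be removed by a dilation.

Radial scattering and its inversion through Hermitian metrics are due to Jarvis \cite{JarRat}. The Dirichlet problem and the subharmonicity of the distance between Hermitian metrics come from Donaldson \cite{DonBou}, and were applied to singular monopoles in \cite{NorMag}. Rapid approximation in measure, and the quasi-analyticity behind Lemma~\ref{th:field}, go back to Gonchar \cite{GonLoc}. The earlier classifications of infinite energy monopoles on $\br^3$ known to us assume periodicity; see Mochizuki \cite{MocPer}. Limits of finite charge monopoles as the charge increases are studied in \cite{SWaBol}.

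\section{The map $\f$}

We write $|\cdot|$ for the Hilbert--Schmidt norm of a matrix, $\av$ for the mean over $z\in S^2$, and $B_r$, $S_r$ for the ball and sphere of radius $r$. We use these standard facts about subharmonic functions \cite[\S3.2]{HorNot}. A sequence bounded in $L^1_{\rm loc}$ has a subsequence converging in $W^{1,1}_{\rm loc}$ to a subharmonic function $v$, and then $\limsup\max v_i\leq\max v$ on each compact set (Hartogs' lemma). A bounded subharmonic function extends over a puncture.

\subsection{Hermitian metrics}
By (\ref{eq:polar}), $\bar\partial_Ag$ solves the differential equation in (\ref{eq:scat}) with zero initial value, so $\bar\partial_Ag=0$. Put $H=g^*g=e^{2\xi}$, with $\xi\in i{\bf g}$. In a stereographic coordinate the second equation in (\ref{eq:polar}) is
\begin{equation}\label{eq:H}
r^2\partial_r(H^{-1}\partial_rH)+(1+|z|^2)^2\partial_{\bar z}(H^{-1}\partial_zH)=0.
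\end{equation}
Conversely, a solution of (\ref{eq:H}) on a spherical shell defines a monopole there, by $g=H^{1/2}$, $\bar\partial_A=g\circ\bar\partial\circ g^{-1}$ and $\nabla_r-\phi=g\circ\partial_r\circ g^{-1}$.

A framed monopole on $\br^3$ is determined by $H$. Indeed, if $\tilde H=H$ then $\tilde gg^{-1}$ is a gauge equivalence on $\br^3-0$. It is parallel, so it extends smoothly to the origin, where it equals $I$.

Define $L=\partial_r^2+r^{-2}\Delta_{S^2}$. Then $\Delta(v/r)=Lv/r$, so $Lv\geq0$ exactly when $v/r$ is subharmonic. The Bianchi identity gives $\nabla^*\nabla\phi=0$. Hence $\Delta|\phi|^2=2|\nabla\phi|^2$, and every invariant convex function of $\phi$ is subharmonic. Each unitary representation of $G$ produces another monopole, so the following lemma applies in any representation.

\begin{lemma}\label{th:basic}
The following hold for solutions of (\ref{eq:H}) on a shell.
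\begin{enumerate}
\item[(a)] If $s$ is a nowhere zero local section with $\bar\partial_As=0=(\nabla_r-\phi)s$, then
\[ L\log|s|\geq2|(\phi s)^\perp|^2/|s|^2,\]
where $\perp$ denotes the component orthogonal to $s$.
\item[(b)] For two solutions, $r^{-1}\log\|\tilde gg^{-1}\|$ is subharmonic. In particular so are $r^{-1}\log\|g^{\pm1}\|$.
\item[(c)] $L|\xi|^2\geq2|\phi|^2$. Moreover $|\phi(x)|\leq C\sup|\xi(y)|/|y|$, where the supremum is over $|x|/2\leq|y|\leq2|x|$, provided this region lies in the shell.
\item[(d)] If $|\phi|\leq a$ on the ball of radius $\rho$ about $x$, then $|\nabla\phi(x)|\leq C(a^2+a/\rho)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Differentiating twice gives
\[ \partial_r^2\log|s|=\big(((\nabla_r\phi)s,s)+2|(\phi s)^\perp|^2\big)/|s|^2.\]
A holomorphic section satisfies $\Delta_{S^2}\log|s|\geq-(Ks,s)/|s|^2$. Add these using (\ref{eq:polar}).

(b) Apply (a) to the section ${\rm Sym}^k(\tilde gg^{-1})$ of the bundle of homomorphisms between symmetric powers. Their rank is polynomial in $k$, so $k^{-1}\log|{\rm Sym}^k(\tilde gg^{-1})|$ converges uniformly to $\log\|\tilde gg^{-1}\|$.

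(c) Diagonalise $\xi$ at a point and put $t=\xi_i-\xi_j$. For any first derivative $\delta$,
\[ (H^{-1}\delta H)_{ij}=\frac{1-e^{-2t}}{t}(\delta\xi)_{ij},\qquad\text{so}\qquad\delta|\xi|^2=\tr(\xi H^{-1}\delta H).\]
Differentiate again and use (\ref{eq:H}). The term $\tr(\partial_{\bar z}\xi\,H^{-1}\partial_zH)$ is non-negative, and so
\[ L|\xi|^2\geq\sum_{i,j}\frac{\sinh2t}{t}|(\partial_r\xi)_{ij}|^2\geq2\sum_{i,j}\frac{\sinh^2t}{t^2}|(\partial_r\xi)_{ij}|^2=2|\phi|^2.\]
The last equality follows from $\partial_rH=2g^*\phi g$. For the second statement, integrate against a cut-off function and apply the mean value inequality to $|\phi|^2$.

(d) The Bochner formula \cite[Ch.~IV]{JTaVor} and Kato's inequality give $\Delta|\nabla\phi|\geq-C|\nabla\phi|^2$. So $|\nabla\phi|+C|\phi|^2$ is subharmonic. Integrating $\Delta|\phi|^2=2|\nabla\phi|^2$ against a cut-off shows that the mean of $|\nabla\phi|^2$ on the ball of radius $\rho/2$ is at most $Ca^2/\rho^2$. Now use the mean value inequality.
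\end{proof}

\begin{lemma}\label{th:compact}
Let $H_i=e^{2\xi_i}$, with $\xi_i\in i{\bf g}$, solve (\ref{eq:H}) on shells exhausting $\br^3-0$. Suppose that $|\xi_i|/r$ is uniformly bounded on bounded sets. Then a subsequence converges smoothly on $\br^3-0$ to the metric $H$ of a framed $G$-monopole on $\br^3$. If $|\xi_i|/r$ is uniformly bounded, this monopole has bounded Higgs field.
\end{lemma}
\begin{proof}
Lemma~\ref{th:basic}(c),(d) bound the Higgs fields and curvatures locally. In local Coulomb gauges \cite{UhlCon} all derivatives of $(A_i,\Phi_i)$ are then bounded. The $g_i$ are bounded solutions of the elliptic system $\bar\partial_Ag=0=(\nabla_r-\phi)g$, so all derivatives of $H_i$ are locally bounded and a subsequence converges.

By (c) the limit has bounded Higgs field near $0$, and everywhere under the last assumption. By (d) its curvature is $O(1/r)$, hence square integrable, near $0$. An isolated singularity of a Yang--Mills--Higgs field in three dimensions with these two properties is removable \cite{SSiRem}.

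Let $g_0$ solve (\ref{eq:scat}) for the extended monopole. Then $g_0^{-1}g$ is independent of $r$ and holomorphic on $S^2$, so it is constant. It lies in $G$ because $H\to I$ at the origin. After a change of framing, $g_0=g$.
\end{proof}

\subsection{Rational maps}
The Green function of $S^2$ is bounded above. Therefore
\begin{equation}\label{eq:green}
\Delta_{S^2}v\geq-n/2\quad\Longrightarrow\quad v\leq\av v+Cn,\quad\av|v-\av v|\leq Cn.
\end{equation}
This applies to $v=\log|p|$, where $p\neq0$ is a holomorphic section of $\bc^N\otimes\co(n)$ and $\co(n)$ has the round metric. For rational maps $\gamma,\gamma'$ of degree at most $n$ define
\[ m(\gamma,\gamma')=-\av\log\chi(\gamma,\gamma')\in[0,\infty],\qquad b(\gamma,r)=\av\log|g(rz)\gamma(z)|.\]
If $\gamma\neq\gamma'$, then (\ref{eq:green}) applied to lifts $p$, $p'$ and to $p\wedge p'$ gives
\begin{equation}\label{eq:prox}
\av|\log\chi(\gamma,\gamma')+m(\gamma,\gamma')|\leq Cn.
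\end{equation}

\begin{lemma}\label{th:b}
Let $\gamma,\gamma'$ have degree at most $n$.
\begin{enumerate}
\item[(a)] $b(\gamma,r)-\frac n2\log r$ is convex in $r$, and $|\partial_rb(\gamma,r)|\leq\av\|\phi(rz)\|$.
\item[(b)] For any two lines, $\big|\log|g\ell|-\log|g\ell'|\big|\leq\log\big(1+\chi(\ell,\ell')e^{2\|\xi\|}\big)$.
\item[(c)] If $m(\gamma,\gamma')\geq2\max_{S_r}\|\xi\|$, then $|b(\gamma,r)-b(\gamma',r)|\leq C(1+n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a lift $p$ of $\gamma$, Lemma~\ref{th:basic}(a) and the curvature of the round metric give $L\log|gp|\geq-n/(2r^2)$. Averaging gives the convexity, and (\ref{eq:scat}) gives the derivative bound. Part (b) follows from $|g\ell'|\leq|g\ell|+\chi\|g\|$ and $|g\ell|\geq\|g^{-1}\|^{-1}$. In (c) we may assume $\gamma\neq\gamma'$. The bound in (b) is then at most $\log2+|\log\chi+m|$, and (\ref{eq:prox}) applies.
\end{proof}

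Consider sequences of rational maps of degree $o(2^j)$. By (\ref{eq:prox}), $\gamma_j\sim\gamma_j'$ if and only if $\liminf2^{-j}m(\gamma_j,\gamma_j')>0$. For this it is enough that $\chi(\gamma_j,\gamma'_j)\leq\exp(-c2^j)$ on sets of measure bounded below.

A {\em shift} of a sequence replaces $\gamma_j$ by $\gamma_{j+k}$ for a fixed $k$. It preserves the class of a rapid sequence and multiplies the constant $c$ by $2^k$. So after a shift we may assume that $c$ is as large as we like, and that $m(\gamma_j,\gamma_{j+1})\geq c2^j$ for all $j\geq0$.

\begin{lemma}\label{th:field}
Let $0<p\leq1$ and let $\ell$ be a measurable map to a projective space.
\begin{enumerate}
\item[(a)] $\ell$ is approximable at a rate with $t_n/n\to\infty$, respectively $\sum t_n^{-p}<\infty$, if and only if $\ell\sim\gamma_j$ for rational maps with $\deg\gamma_j=o(2^j)$, respectively $\sum2^{-pj}\deg\gamma_j<\infty$.
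\item[(b)] $\cb$ is a field. The map $\ell$ has homogeneous coordinates in $\cb$ if and only if $\ell\sim\gamma_j$ for rational maps with $\sum2^{-j}\deg\gamma_j<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Given the rate, let $n_j$ be the least $n$ with $t_n\geq2^j$ and put $\gamma_j=\ell_{n_j}$. Then $\ell\sim\gamma_j$, and $n_j\leq1+\#\{n:t_n<2^j\}$ gives the condition on degrees. Conversely, $n_j=j+\max_{i\leq j}\deg\gamma_i$ satisfies the same condition as $\deg\gamma_j$. For $n_j\leq n<n_{j+1}$ take $\ell_n=\gamma_j$ and $t_n=c2^{j-1}$.

(b) Sums and products of approximants show that $\cb$ is a ring. Suppose $h\in\cb$, with $h\sim\gamma_j$, vanishes on a set of positive measure. Then $\gamma_j\sim0$ by the remark above, so $h=0$. Any other $h$ is non-zero almost everywhere, and $1/h\sim1/\gamma_j$.

If $\ell$ has coordinates in $\cb$, approximate each one and clear denominators. Conversely, a generic linear form is non-zero on $\ell(z)$ for almost every $z$, by Fubini's theorem. The corresponding affine coordinates of $\ell$ are approximated by those of $\gamma_j$.
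\end{proof}

\subsection{A good sphere}
Consider any framed $U(N)$-monopole on $\br^3$, on a vector bundle $E$. Let $\lambda=(\lambda_1\leq\dots\leq\lambda_N)$ be the eigenvalues of $\phi$. For $R>0$ put
\[ a=2+RM(4R),\qquad\omega(R)=\inf_{c\in\br^N}\frac{R}{|B_{4R}|}\int_{B_{4R}}|\lambda-c|.\]
Constants in this subsection depend only on $N$.

\begin{proposition}\label{th:approx}
There are $\rho\in[R,2R]$ and a set $Z\subset S^2$, of at least half the total area, such that for each $z_0\in Z$ some rational map $\gamma:S^2\to\bp^{N-1}$ satisfies
\[ \deg\gamma\leq C(1+\omega(R)),\qquad b(\gamma,\rho)\leq-\log\|g(\rho z_0)^{-1}\|+C(\omega(R)+\log a).\]
\end{proposition}

The statement is invariant under dilation, so we take $R=1$ and write $\omega=\omega(1)$. We will construct a holomorphic section of $E\otimes\co(n)$ by H\"ormander's method \cite{HorEst}. To keep $n$ of the order of $\omega$, we first remove part of the curvature by integration by parts.

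\begin{lemma}\label{th:sphere}
There are $\rho\in[1,2]$ and a continuous function $W$ on $S^2$, with $1\leq W\leq Ca^4$ and $\av W\leq C(1+\omega)$, such that on $S^2\times\{\rho\}$
\[ \int|\nabla\alpha|^2+(K\alpha,\alpha)+W|\alpha|^2\geq\int|\alpha|^2.\]
Here $\alpha$ is any section of the tensor product of $E$ with any line bundle with unitary connection.
\end{lemma}
\begin{proof}
Write $\jb t=(1+t^2)^{1/2}$, $\lambda_{ij}=\lambda_i-\lambda_j$ and $T=[\phi,\,\cdot\,]$. At a given point let the covectors $\eta_{ij}$ be the entries of $\nabla\phi$ in an orthonormal eigenbasis of $\phi$. Consider
\[ \Psi=\tr(1+T^2)^{1/2}=\sum_{i,j}\jb{\lambda_{ij}},\]
which is a smooth invariant function of $\phi$. Its derivative with respect to $\lambda_i$ is $\Psi_i=2\sum_k\lambda_{ik}/\jb{\lambda_{ik}}$. Since $t/\jb t$ is increasing, the terms $k=i,j$ show that $(\Psi_i-\Psi_j)/\lambda_{ij}\geq4/\jb{\lambda_{ij}}$. By second order perturbation theory this quotient is the coefficient of $|\eta_{ij}|^2$ in the Hessian of $\Psi$. As $\nabla^*\nabla\phi=0$, we obtain
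\begin{equation}\label{eq:psi}
\Delta\Psi\geq\sum_{i\neq j}\frac{|\eta_{ij}|^2}{\jb{\lambda_{ij}}}+\sum_{i,j}\frac{|\eta_{ii}-\eta_{jj}|^2}{\jb{\lambda_{ij}}^3}.
\end{equation}
The bound on the Hessian extends to repeated eigenvalues by continuity.

A subharmonic function satisfies $\int_{B_2}(\Delta v+|\nabla v|)\leq C\int_{B_4}|v-c|$ for any constant $c$. Apply this to $\Psi$ and to the sums $\lambda_q+\dots+\lambda_N$, which are Lipschitz functions of $\lambda$. The result is
\begin{equation}\label{eq:psiint}
\int_{B_2}(\Delta\Psi+|\nabla\lambda|)\leq C\omega.
\end{equation}
The one-sided directional derivatives of $\lambda$ are the eigenvalues of the compressions of $\nabla\phi$ to the eigenspaces of $\phi$. So $|\eta_{ii}|\leq C|\nabla\lambda|$ wherever $\lambda$ is differentiable, which is almost everywhere.

Now restrict to $S^2\times\{\rho\}$, with $\rho\in[1,2]$. Put $\theta(t)=t/(1+t^2)$ and $B=-i\theta(T)d^A\phi$. Since $*d^Ad^A\phi=iTK$,
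\[ K-*d^AB=(1+T^2)^{-1}K+iQ,\qquad Q=*\big(d^A\theta(T)\wedge d^A\phi\big).\]
The derivative of a function of a Hermitian operator is given by divided differences $\theta[\,\cdot\,,\cdot\,]$. This yields
\[ Q_{ij}=\sum_kc(\lambda_{ik},\lambda_{kj})*(\eta_{ik}\wedge\eta_{kj}),\qquad c(s,t)=\theta[s+t,t]+\theta[s+t,s].\]
We have $|\theta[s+t,t]|\leq C/\jb s$ always, and $|\theta[s+t,t]|\leq C/\jb t^2$ if $|t|\geq2|s|$. Thus $|c(s,t)|\leq C\jb s^{-1/2}\jb t^{-1/2}$, and by (\ref{eq:psi}) the terms with $k\neq i,j$ are bounded by $C\Delta\Psi$. The other terms add up to
\[ c(0,\lambda_{ij})*\big((\eta_{ii}-\eta_{jj})\wedge\eta_{ij}\big).\]
This is also bounded by $C\Delta\Psi$, because $|c(0,t)|\leq C\jb t^{-3/2}\jb t^{-1/2}$. Directly from (\ref{eq:psi}) and (\ref{eq:polar}) we have $|B|^2\leq C\Delta\Psi$ and $|(1+T^2)^{-1}K|\leq C(1+\sum|\eta_{ii}|+\Delta\Psi)$.

Define $W=1+|B|^2+|K-*d^AB|$. By (\ref{eq:psiint}) and Fubini's theorem, $\av W\leq C(1+\omega)$ for some $\rho$. Also $W\leq C(1+|\nabla\phi|^2)\leq Ca^4$ by Lemma~\ref{th:basic}(d). Finally, integration by parts gives
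\[ \Big|\int((*d^AB)\alpha,\alpha)\Big|\leq2\int|B||\alpha||\nabla\alpha|\leq\int|\nabla\alpha|^2+|B|^2|\alpha|^2,\]
and the inequality follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{th:approx}]
Choose a smooth function $k$ with $W\leq k\leq W+1$ and $\int k=2\pi(n-1)$ for an integer $n$. Then $n\leq C(1+\omega)$. Solve $\Delta_{S^2}\psi=k-(n-1)/2$ with $\av\psi=0$, so that the norm $e^{-\psi}|\cdot|$ on $\co(n-1)$ has curvature $k$. For $(0,1)$-forms with values in $E\otimes\co(n-1)$, the Weitzenb\"ock formula and Lemma~\ref{th:sphere} give
\[ 2\int|\bar\partial^*\alpha|^2=\int|\nabla\alpha|^2+(K\alpha,\alpha)+(k+1)|\alpha|^2\geq2\int|\alpha|^2\]
in the weighted norm. Hence every such form $\alpha$ equals $\bar\partial t$ for a section $t$ with $\|e^{-\psi}t\|_{L^2}\leq\|e^{-\psi}\alpha\|_{L^2}$.

By (\ref{eq:green}) the set $Z=\{\psi\geq-Cn\}$ has at least half the area, for a suitable $C$. Let $z_0\in Z$ and let $D$ be the disk of radius $\epsilon a^{-4}$ about it, with $\epsilon$ a small constant. Since $|\nabla\psi|\leq C\sup|\Delta_{S^2}\psi|\leq Ca^4$, we have $\psi\geq-Cn$ on $D$.

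Choose a unit vector $v\in E_{\rho z_0}$ with $|g^{-1}v|=\|g^{-1}\|$. In a radial gauge on $D$ the connection form is bounded by $Ca^{-2}$. Iterating the Cauchy transform therefore gives a holomorphic section $s_0$ of $E|_D$ with $s_0(z_0)=v$ and $|s_0|\leq2$. Take holomorphic sections $\zeta_0,\zeta_1$ of $\co(1)$ with $\zeta_0(z_0)=0$ and $|\zeta_0|^2+|\zeta_1|^2=1$. Take a standard cut-off $\kappa$ on $D$ which equals one on the disk of half the radius. Solve
\[ \bar\partial t=\zeta_0^{-1}(\bar\partial\kappa)s_0\zeta_1^n\qquad\text{and put}\qquad s=\kappa s_0\zeta_1^n-\zeta_0t.\]
Then $s$ is a holomorphic section of $E\otimes\co(n)$, with $s(z_0)=v\zeta_1^n$ and $\|e^{-\psi}s\|_{L^2}\leq Ca^4e^{Cn}$. Jensen's inequality gives $\av\log|s|\leq C(n+\log a)$.

The section $p=g^{-1}s$ of $\bc^N\otimes\co(n)$ is holomorphic, and $\av\log|p|\geq\log\|g(\rho z_0)^{-1}\|-Cn$ by (\ref{eq:green}). Let $\gamma$ be the rational map it defines. Then $b(\gamma,\rho)=\av\log|s|-\av\log|p|$ has the stated bound.
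\end{proof}

\subsection{Bounded Higgs field}\label{sec:defn}
A bounded subharmonic function on $\br^3$ has the Riesz representation
\[ v(x)=\sup v-\int\frac{d\nu(y)}{|x-y|},\qquad\int\frac{d\nu(y)}{1+|y|}<\infty.\]
We need two consequences. The first is that
\begin{equation}\label{eq:radial}
v(rz)\to\sup v\quad\text{as }r\to\infty,\text{ for almost every }z.
\end{equation}
Indeed, the potential of a compactly supported part of $\nu$ tends to zero, and the tail is controlled by $\av\sup_r|rz-y|^{-1}\leq C/|y|$. For the second, subtract $1/|y|$ from the kernel when $|y|>8R$. This gives a constant $c$ with
\begin{equation}\label{eq:osc}
\frac R{|B_{4R}|}\int_{B_{4R}}|v-c|\leq C\int\min(1,R^2/|y|^2)\,d\nu(y).
\end{equation}

Let $O\subset i{\bf g}$ be an adjoint orbit with eigenvalues $\mu_1\leq\dots\leq\mu_N$, and put $\nu_q=\mu_1+\dots+\mu_q$. Call $q$ a {\em gap} if $\mu_q<\mu_{q+1}$. For each gap, an element of $O$ has a unique eigenline $\ell_q\subset\Lambda^q\bc^N$ with the lowest eigenvalue $\nu_q$. These lines embed $O$ as the flag variety $G^c/P$ in a product of projective spaces. A map $S^2\to O$ lies in $O(\cb)$ when each $\ell_q$ has homogeneous coordinates in $\cb$.

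\begin{proposition}\label{th:defb}
If $\Phi$ is bounded then $f(z)=\lim\xi(rz)/r$ exists for almost every $z$, and
\begin{equation}\label{eq:track}
\log\big\|\big(g(rz)e^{-rf(z)}\big)^{\pm1}\big\|=o(r).
\end{equation}
Moreover $f\in O(\cb)$ for some orbit $O$.
\end{proposition}
\begin{proof}
Each $r^{-1}\log\|\Lambda^qg\|$ is bounded and subharmonic, so by (\ref{eq:radial}) it has the same limit along almost every ray. In a radial gauge $g(r'z)g(rz)^{-1}$ is bounded for $|r-r'|\leq1$. Under these two conditions the deterministic form of Oseledets' theorem \cite[Prop.~1.3]{RueErg} says that $(g^*g)^{1/2r}$ converges to some $e^{f}$. It also says that $r^{-1}\log|gv|\to\mu$ when $v$ is an eigenvector of $f$ with eigenvalue $\mu$. This bounds $ge^{-rf}$, and the determinant then bounds its inverse, which proves (\ref{eq:track}). The same argument shows that $f$ has almost everywhere constant spectrum in each irreducible representation of $G$. So $f$ takes values in one orbit $O$.

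Fix a gap $q$ and work in the representation $\Lambda^q\bc^N$. Applying (\ref{eq:osc}) to the sums of the largest eigenvalues of $\phi$ gives
\[ \sum_{j\geq0}2^{-j}\omega(2^j)<\infty.\]
Use Proposition~\ref{th:approx} with $R=2^j$. Since $-r^{-1}\log\|g^{-1}\|\to\nu_q$ in measure, a suitable choice of $z_0$ gives $\rho_j\in[2^j,2^{j+1}]$ and $\gamma_j$ with
\[ \sum2^{-j}\deg\gamma_j<\infty,\qquad b(\gamma_j,\rho_j)\leq(\nu_q+o(1))\rho_j.\]
By (\ref{eq:radial}) we have $\log|g\gamma_j|\geq-\log\|g^{-1}\|\geq\nu_qr$ everywhere. Hence $\rho_j^{-1}\log|g(\rho_jz)\gamma_j|\to\nu_q$ in measure, and by (\ref{eq:track}) the same holds with $e^{\rho_jf}$ in place of $g$. But
\[ |e^{\rho f}\gamma_j|\geq e^{\rho(\nu_q+\mu_{q+1}-\mu_q)}\chi(\ell_q,\gamma_j).\]
Therefore $\ell_q\sim\gamma_j$, and Lemma~\ref{th:field} completes the proof.
\end{proof}

\subsection{Slow monopoles}
Let $G=SU(2)$. The metrics $H$ lie in hyperbolic three-space, with distance $d(H,\tilde H)=\log\|\tilde gg^{-1}\|$. In a radial gauge, $g$ is a horizontal lift of the curve $r\mapsto H(rz)$. So the velocity and covariant acceleration of this curve are represented by $\phi$ and $\nabla_r\phi$, and its speed is $\|\phi\|$. Put
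\[ \sigma=\|\xi\|=d(I,H),\qquad u(r)=\av\sigma(rz).\]
Since $\sigma/r$ is subharmonic, $u(r)/r$ is non-decreasing, and the Poisson formula gives
\begin{equation}\label{eq:poisson}
\sup_{B_{3R/4}}\sigma/r\leq Cu(R)/R.
\end{equation}
When $\Phi\not\equiv0$ we define $r_j$ by $u(r_j)=2^j$. Then $r_j<r_{j+1}\leq2r_j$.

Call a sequence of framed monopoles {\em linear with slopes} $a_i$ if $a_i\to\infty$ and $u_i(r)/a_i\to r$ for every $r>0$.

\begin{lemma}\label{th:linear}
Let $a_i\to\infty$. A sequence is linear with slopes $a_i$ if and only if $M_i(r)/a_i\to1$ for every $r>0$. In that case the following hold.
\begin{enumerate}
\item[(a)] There is a subsequence such that, for almost every $z$ and on every compact interval in $(0,\infty)$, the curve $r\mapsto H_i(rz)$ has total curvature $o(1)$ and, uniformly,
\[ d(H_i(rz),H_i(r'z))=(1+o(1))a_i|r-r'|,\qquad\sigma_i(rz)/a_i\to r.\]
\item[(b)] For each $R$ there are rational maps $\gamma_i$ of degree $o(a_i)$ with $b(\gamma_i,r)/a_i\to-r$ uniformly on $(0,R]$.
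\end{enumerate}
\end{lemma}
\begin{proof}
Under either assumption $\|\phi_i\|/a_i$ is locally bounded, by (\ref{eq:poisson}) and Lemma~\ref{th:basic}(c). Let $\psi$ be the subharmonic limit of a subsequence. We claim that $\psi=1$.

If $M_i(r)/a_i\to1$, then $\psi\leq1$, and by Hartogs' lemma its supremum over each $B_r$ is $1$. So $\psi(0)=1$, and $\psi=1$ by the maximum principle. If $u_i(r)/a_i\to r$, any limit of $\sigma_i/(a_ir)$ is subharmonic with all spherical means equal to $1$. It is therefore harmonic and non-negative, so it equals $1$. Passing to the limit in $|\partial_r\sigma_i|\leq\|\phi_i\|$ and $L\sigma_i^2\geq2\|\phi_i\|^2$ gives $\psi\geq1$ and $\psi\leq1$.

The claim implies that $M_i(r)/a_i\to1$ and $\omega_i(R)=o(a_i)$. Since $\Delta|\phi_i|^2=2|\nabla\phi_i|^2$, it also implies that $\nabla\phi_i/a_i\to0$ in $L^2_{\rm loc}$. Along a subsequence and on almost every ray, the speed is thus $(1+o(1))a_i$ locally uniformly, and the total curvature tends to zero.

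In non-positive curvature, the angle between a curve and the geodesic from its initial point is at most the total curvature. This gives the formula for distances. Together with $\sigma_i\leq rM_i(r)$ for small $r$ it gives $\sigma_i/a_i\to r$, and hence $u_i/a_i\to r$. This proves the equivalence and (a).

Part (a) applies to every subsequence, so $\sigma_i(\rho_iz)/a_i-\rho_i\to0$ in measure for any $\rho_i\in[R,2R]$. Proposition~\ref{th:approx} now gives $\gamma_i$ of degree $o(a_i)$ with $b(\gamma_i,\rho_i)\leq-(\rho_i-o(1))a_i$. Since $b(\gamma_i,0)=0$ and $|\partial_rb|\leq(1+o(1))a_i$, (b) follows.
\end{proof}

Apply the lemma to dilations of one monopole. It shows that the monopole is slow if and only if $r_{j+1}/r_j\to2$, and that in this case $u(r)/(rM(r))\to1$.

For any monopole with $\Phi\not\equiv0$ and any rational maps $\gamma_j$ put
\begin{equation}\label{eq:delta}
\delta_j=1+2^{-j}b(\gamma_j,r_j)\geq0.
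\end{equation}
Say that $(\gamma_j)$ {\em represents} the monopole if $\deg\gamma_j=o(2^j)$ and $\delta_j\to0$. For a slow monopole $\sigma\leq(1+o(1))2^j$ on $S_{r_j}$, so $\delta_j\to0$ is equivalent to
\begin{equation}\label{eq:rep}
2^{-j}\log|g(r_jz)\gamma_j(z)|\to-1\quad\text{in measure.}
\end{equation}

\begin{proposition}\label{th:defs}
A slow monopole has representing sequences. They are rapid, and all lie in one class $\f(A,\Phi)\in\cR$, which is unchanged by dilation. Every sufficiently large shift of any sequence in this class represents the monopole.
\end{proposition}
\begin{proof}
Existence follows from Lemma~\ref{th:linear}(b), applied to the dilations by $r_j$. If $(\gamma_j)$ represents the monopole then so does $(\gamma_{j+1})$, because
\[ b(\gamma_{j+1},r_j)\leq b(\gamma_{j+1},r_{j+1})+(r_{j+1}-r_j)M(r_{j+1})=-(1-o(1))2^j.\]
By (\ref{eq:wedge}),
\begin{equation}\label{eq:mb}
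m(\gamma,\gamma')\geq-b(\gamma,r)-b(\gamma',r).
\end{equation}
So any two representing sequences are equivalent, and in particular each is rapid. Dilation does not change $\delta_j$. The last statement follows from Lemma~\ref{th:b}(c).
\end{proof}

\section{Existence}

We use the solution of the Dirichlet problem for Hermitian Yang--Mills metrics.

\begin{thm}[Donaldson \cite{DonBou}]
On a holomorphic vector bundle over a compact K\"ahler manifold with non-empty boundary, each smooth Hermitian metric along the boundary has exactly one smooth extension $H$ with $\Lambda F_H=0$.
\end{thm}

Apply this to the trivial bundle over $([R^{-1},R]\times\br/\mathbb{Z})\times S^2$, where the first factor has the metric $r^{-2}(dr^2+dy^2)$. If the boundary values are independent of $y$ then so is the solution, and its equation is (\ref{eq:H}). So (\ref{eq:H}) can be solved on a shell with any smooth boundary values.

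\begin{proposition}\label{th:existb}
Every $f\in O(\cb)$ comes from a framed $G$-monopole with bounded Higgs field.
\end{proposition}
\begin{proof}
First let $G=U(N)$, and put $M_0=\sum|\mu_i|$. For each gap $q$ choose rational maps $\gamma_j\sim\ell_q$ of degree at most $n_j$, where $n_j\geq1$ is non-decreasing and $\sum2^{-j}n_j<\infty$. Shift them so that $c\geq4M_0$, both in $\gamma_j\sim\ell_q$ and in $m(\gamma_j,\gamma_{j+1})\geq c2^j$.

Since $O$ is connected, smooth maps $S^2\to O$ are dense in measure. Choose smooth maps $f_J:S^2\to O$ whose lines are within $\exp(-c2^J)$ of the lines $\ell_q$ outside sets of measure $1/J$. Solve (\ref{eq:H}) on $2^{-J}\leq r\leq2^J$ with $H=\exp(2rf_J)$ on both boundary spheres.

Apply the maximum principle to $r^{-1}\log\|\Lambda^qg^{\pm1}\|$ for every $q$. It shows that the sum of the $q$ smallest eigenvalues of $\xi$ is at least $\nu_qr$, with equality for $q=N$. It also shows that $\|\xi\|\leq M_0r$ in each $\Lambda^q\bc^N$. By Lemma~\ref{th:compact} a subsequence converges, as $J\to\infty$, to a monopole with bounded Higgs field. Let $f'$ be its image under $\f$. Then $\nu_q'\geq\nu_q$ and $\nu_N'=\nu_N$. We must show that no mass has been lost.

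Fix a gap $q$ and work in $\Lambda^q\bc^N$. For the $J$th solution put
\[ \beta_j=b(\gamma_j,2^j)-2^j\nu_q\geq0,\qquad s_j=2^{-j}(\beta_{j+1}-\beta_j).\]
Apply Lemma~\ref{th:b}(a) to $\gamma_j$ at the radii $2^{j-1}$, $2^j$ and $2^{j+1}$. Then use Lemma~\ref{th:b}(c) to replace $\gamma_j$ by $\gamma_{j\pm1}$ at the radius $2^{j\pm1}$. The result is
\[ s_{j-1}\leq s_j+C2^{-j}n_{j+1},\qquad1\leq j<J.\]
The boundary condition and Lemma~\ref{th:b}(b) give $\beta_J=o(2^J)$, so $s_{J-1}\leq o(1)$. Summing and letting $J\to\infty$, we find that the limiting monopole satisfies
\begin{equation}\label{eq:slope}
s_j\leq C\sum_{k>j}2^{-k}n_k.
\end{equation}
The right side tends to zero, so $\beta_j=o(2^j)$.

Now $\beta_j$ is the mean of a non-negative function. Hence $2^{-j}\log|g(2^jz)\gamma_j|\to\nu_q$ in measure, and by Lemma~\ref{th:b}(b) the same holds for $\ell_q$. By (\ref{eq:track}) no line has growth exponent below $\nu_q'$. So $\nu_q'=\nu_q$ at each gap. The function $q\mapsto\nu_q'$ is convex and $q\mapsto\nu_q$ is affine between gaps, so they agree for all $q$. At a gap, $\ell_q'$ is the only line with exponent $\nu_q$. Thus $\ell_q'=\ell_q$ and $f'=f$.

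For general $G$, construct the $U(N)$-monopole associated to $f$. Let $w$ be a $G$-invariant unit vector in a tensor representation of $U(N)$. Then $fw=0$, so by (\ref{eq:track}) the bounded subharmonic function $r^{-1}\log|gw|$ has radial limit zero. By (\ref{eq:radial}), $(Hw,w)\leq1$. The dual representation gives $(H^{-1}w,w)\leq1$, and together these force $\xi w=0$. A closed subgroup of $U(N)$ is the common stabiliser of its invariant tensors, so $\xi\in i{\bf g}$. By Lemma~\ref{th:compact}, $H$ comes from a framed $G$-monopole.
\end{proof}

For a general rapid sequence the errors in this argument are not summable. The next proposition shows that they still do not accumulate, because the defect (\ref{eq:delta}) is repeatedly corrected as one passes to smaller spheres.

\begin{proposition}\label{th:down}
There is an absolute constant $c_0$ with the following property. Let $n_j=o(2^j)$ be positive and non-decreasing, and let $\eta>0$. Suppose that
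\[ \deg\gamma_j\leq n_j,\qquad m(\gamma_j,\gamma_{j+1})\geq c_02^j\qquad(j\geq0),\]
and that a framed $SU(2)$-monopole with $\Phi\not\equiv0$ has $\liminf\delta_j=0$. Then
\[ \delta_j\leq\eta,\qquad r_{j+1}/r_j\geq2-\eta\qquad\text{for all }j\geq j(\eta),\]
where $j(\eta)$ depends only on $\eta$ and the sequence $(n_j)$.
\end{proposition}
\begin{proof}
Put $\kappa_j=2r_j/r_{j+1}\in[1,2)$ and $b=b(\gamma_{j+1},\,\cdot\,)$. For $0<t<1/4$ we have $|b(tr_{j+1})|\leq u(tr_{j+1})\leq t2^{j+1}$. Lemma~\ref{th:b}(a) on the interval $[tr_{j+1},r_{j+1}]$ gives
\[ b(r_j)\leq\tfrac12\kappa_jb(r_{j+1})+C(t2^j+n_{j+1}|\log t|).\]
Taking $t=2^{-j}n_{j+1}$, we obtain
\[ -1\leq2^{-j}b(r_j)\leq-\kappa_j(1-\delta_{j+1})+o(1).\]
If $\delta_{j+1}\leq1/4$ and $j$ is large, this implies $\kappa_j\leq3/2$. Then (\ref{eq:poisson}) gives $2\max_{S_{r_j}}\sigma\leq c_02^j$ for an absolute constant $c_0$. So Lemma~\ref{th:b}(c) lets us replace $\gamma_{j+1}$ by $\gamma_j$. For large $j$, therefore,
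\begin{equation}\label{eq:step}
\delta_{j+1}\leq\tfrac14\quad\Longrightarrow\quad\delta_j+\tfrac34(\kappa_j-1)\leq\delta_{j+1}+\epsilon_j.
\end{equation}
Here the numbers $\epsilon_j\to0$ and the meaning of large depend only on $(n_j)$.

Let $\eta\leq1/8$. We claim that there are $k$ and $j_1$, depending only on $\eta$ and $(n_j)$, with this property: if $j\geq j_1$ and $\delta_j\leq1/8$, then $\delta_i\leq\eta$ for some $i$ with $j-k\leq i<j$.

Suppose not. For each $k$ choose a counterexample with $j\geq2k$ so large that (\ref{eq:step}) holds on $[j-k,j]$ and the sum of the $\epsilon_i$ over this range is at most $1/8$. By (\ref{eq:step}), $\delta_i\leq1/4$ throughout the range, and
\[ \sum_{j-k\leq i<j}(\kappa_i-1)\leq1.\]
Divide the range into blocks of length about $\sqrt k$, and let $i=i(k)$ be the middle of the block with the least sum. As $k\to\infty$ we have $\kappa_{i+l}\to1$ for every fixed $l\in\mathbb{Z}$. Dilate each counterexample so that $r_i=1$. Since $u(r)/r$ is monotone, they form a linear sequence with slopes $2^i$.

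Take $\gamma$ from Lemma~\ref{th:linear}(b), with $R=2$. By (\ref{eq:mb}) at the radius $r_{i+1}$,
\[ m(\gamma,\gamma_{i+1})\geq(\tfrac74-o(1))2^{i+1},\qquad\text{whereas}\qquad2\max_{S_{r_i}}\sigma=(2+o(1))2^i.\]
Two applications of Lemma~\ref{th:b}(c) give $b(\gamma_i,r_i)=b(\gamma,r_i)+o(2^i)=-(1+o(1))2^i$. So $\delta_i\to0$, a contradiction which proves the claim.

By assumption there are arbitrarily large $j$ with $\delta_j\leq\eta$. By the claim, such indices recur with gaps at most $k$ all the way down to $j_1$. Then (\ref{eq:step}) gives $\delta_j\leq2\eta$ and $\kappa_j\leq1+4\eta$ for all $j$ beyond an index depending only on $\eta$ and $(n_j)$. As $\eta$ is arbitrary, the proposition follows.
\end{proof}

\begin{cor}\label{th:exists}
Every class in $\cR$ comes from a slow monopole.
\end{cor}
\begin{proof}
Shift a sequence in the class so that $m(\gamma_j,\gamma_{j+1})\geq c_02^j$ for all $j$, and put $n_j=1+\max_{i\leq j}\deg\gamma_i$. For each $J$, Proposition~\ref{th:existb} gives a monopole whose limit $f$ has eigenvalues $\pm1$ and lowest eigenline $\gamma_J$. By (\ref{eq:track}) it is represented by the sequence $(\gamma_{\min(j,J)})_j$. So Proposition~\ref{th:down} applies, uniformly in $J$.

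Dilate these monopoles so that $r_{j_0}=1$, where $j_0=j(1/2)$. Then $(3/2)^{j-j_0}\leq r_j\leq2^{j-j_0}$ for $j\geq j_0$. By (\ref{eq:poisson}) and Lemma~\ref{th:compact}, a subsequence converges as $J\to\infty$ to a framed monopole with $u(1)=2^{j_0}$. For each $j\geq j_0$ the numbers $r_j$ and $\delta_j$ converge, so the conclusions of Proposition~\ref{th:down} hold in the limit. The limit is therefore slow and represented by $(\gamma_j)$.
\end{proof}

\section{Uniqueness}

\begin{proposition}\label{th:uniqb}
A framed monopole with bounded Higgs field is determined by $f$.
\end{proposition}
\begin{proof}
Suppose two monopoles have the same $f$. The functions $r^{-1}\log\|(\tilde gg^{-1})^{\pm1}\|$ are bounded and subharmonic, and by (\ref{eq:track}) they tend to zero along almost every ray. By (\ref{eq:radial}) both are non-positive. So $\tilde gg^{-1}$ is unitary and $\tilde H=H$.
\end{proof}

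Propositions~\ref{th:defb}, \ref{th:existb} and \ref{th:uniqb} prove Theorem~\ref{th:bounded}. The estimates also describe the distribution of energy.

\begin{cor}\label{th:energy}
Consider an $SU(2)$-monopole with bounded Higgs field $\Phi\not\equiv0$ and Jarvis map $\ell$. It has finite energy if and only if $\ell$ is rational. For $0<p<1$, the integral $\int|F_A|^2(1+|x|)^{-p}$ is finite if and only if $\ell$ is approximable at a rate with $\sum t_n^{-p}<\infty$.
\end{cor}
\begin{proof}
Dilate so that $\sup\|\phi\|=1$. The monopole is slow, so $u(r)/r\to1$, the eigenvalues of $f$ are $\pm1$ and $\ell=\ell_1$. The Riesz measure of $\|\phi\|^2$ is $|F_A|^2dx/4\pi$. In (\ref{eq:osc}) for this function the constant $c$ tends to $1$, so for large $R$ the same bound holds for $\|\phi\|$. The approximants in Proposition~\ref{th:defb} therefore satisfy
\[ \deg\gamma_j\leq C+C\int\min(1,4^j/|x|^2)|F_A|^2.\]
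A limit in measure of rational maps of bounded degree is rational. With Lemma~\ref{th:field}(a), this proves the forward implications.

Conversely, let $\ell\sim\gamma_j$ with $\deg\gamma_j\leq n_j$, as in Proposition~\ref{th:existb}. By uniqueness our monopole satisfies (\ref{eq:slope}). The Riesz representation gives $\int_{B_R}|F_A|^2\leq CR(1-\av\|\phi(Rz)\|)$. Since $\av\|\phi\|$ is non-decreasing in $r$, Lemma~\ref{th:b}(a),(c) and (\ref{eq:slope}) give
\[ \int_{B_{2^j}}|F_A|^2\leq C\big(b(\gamma_j,2^j)-b(\gamma_j,2^{j-1})+2^{j-1}\big)\leq C\sum_{k\geq j}2^{j-k}n_k.\]
The right side is bounded if $n_k$ is bounded. It is summable against $2^{-pj}$ if $\sum2^{-pk}n_k<\infty$.
\end{proof}

For two slow monopoles in the same class we will only know that $d(H,\tilde H)/r$ is small compared with $M(r)$, and only after a dilation that depends on the scale. The maximum principle alone cannot use this. We need the following improvement on smaller balls, in the manner of the excess decay lemmas of regularity theory.

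\begin{lemma}\label{th:excess}
Let $H_i$ and $\tilde H_i$ be linear sequences with the same slopes $a_i$, and suppose that
\[ 0<e_i=\sup_{B_1}d(H_i,\tilde H_i)/r=o(a_i).\]
Then along a subsequence there are $\lambda_i>0$ such that, for $0<\theta\leq1/4$,
\[ \sup_{x\in B_\theta}d(H_i(\lambda_ix),\tilde H_i(x))/r\leq(C\theta+o(1))e_i,\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Pass to a subsequence so that Lemma~\ref{th:linear}(a) holds for both sequences, and so that $e_i$ either tends to infinity or is bounded. We first show that, along a further subsequence, for almost every $x=rz\in B_1$ there are $\rho_i\to r$ with
\begin{equation}\label{eq:close}
d(H_i(\rho_iz),\tilde H_i(x))=o(e_i).
\end{equation}

Suppose $e_i\to\infty$. Over $[r/2,1]$ the two curves in hyperbolic space are uniform quasi-geodesics. By the Morse lemma each lies at bounded Hausdorff distance from the geodesic joining its ends. Corresponding ends are at most $e_i$ apart, while the distance from $\tilde H_i(x)$ to the ends is of order $a_i\gg e_i$. Geodesic quadrilaterals are thin, so $\tilde H_i(x)$ is at bounded distance from a point $H_i(\rho_iz)$. Lemma~\ref{th:linear}(a) gives $\rho_i\to r$, proving (\ref{eq:close}).

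Suppose $e_i$ is bounded. Put $s=\tilde g_ig_i^{-1}$ and $D=d(H_i,\tilde H_i)$. At a given point choose unitary bases in which $s={\rm diag}(e^D,e^{-D})$, and let $\alpha,\tilde\alpha$ be the upper off-diagonal entries of $\phi_i,\tilde\phi_i$. The off-diagonal part of $\tilde\phi_is-s\phi_i$ has squared norm
\[ |e^{-D}\tilde\alpha-e^D\alpha|^2+|e^D\tilde\alpha-e^{-D}\alpha|^2\geq(2\cosh2D-2)|\alpha|^2.\]
Also $|\alpha|=\|\phi_i\|\sin\vartheta$, where $\vartheta$ is the angle between the velocity of $H_i$ and the geodesic to $\tilde H_i$. As $D$ is bounded, Lemma~\ref{th:basic}(a) gives a constant $c>0$ with
\[ L\log\cosh2D\geq c\,D^2\|\phi_i\|^2\sin^2\vartheta.\]
Integrate against a cut-off function and use $0\leq\log\cosh2D\leq2e_i^2$. Since $\|\phi_i\|\to\infty$ almost everywhere, $e_i^{-1}D\sin\vartheta\to0$ in measure, and so almost everywhere along a subsequence. Now move a distance $D$ along the curve $H_i$, forwards or backwards according to the sign of $\cos\vartheta$. The length is bounded and the total curvature is $o(1)$, so we end within $O(D(\sin\vartheta+o(1)))$ of $\tilde H_i(x)$. This proves (\ref{eq:close}).

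For $\tau\in\br$ define
\[ v_i^\tau(x)=\frac{d\big(H_i((1+\tau e_i/a_i)x),\tilde H_i(x)\big)}{e_ir},\qquad w_i(x)=\frac{a_i(\rho_i-r)}{e_ir}.\]
A dilated monopole is a monopole, so each $v_i^\tau$ is subharmonic on $B_1$. It is bounded by $1+|\tau|+o(1)$. By (\ref{eq:close}) and Lemma~\ref{th:linear}(a),
\[ v_i^\tau-|w_i-\tau|\to0\quad\text{almost everywhere.}\]
The case $\tau=0$ shows that $|w_i|\leq1+o(1)$. Hence the subharmonic functions $v_i^{-2}-2$ and $v_i^2-2$ are asymptotic to $w_i$ and $-w_i$. Along a subsequence they converge in $L^1$ and almost everywhere, to $w$ and $-w$ say. Both limits are subharmonic, so $w$ is harmonic, and $|w|\leq1$.

Take $\tau=w(0)$. Then $v_i^\tau$ converges in $L^1$ to $|w-w(0)|$, which is at most $C\theta$ on $B_{2\theta}$. The mean value inequality gives the result with $\lambda_i=1+\tau e_i/a_i$.
\end{proof}

\begin{proposition}\label{th:uniqs}
Two slow monopoles with the same class in $\cR$ differ by a dilation.
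\end{proposition}
\begin{proof}
Define the non-decreasing function
\[ X(R)=\inf_{\lambda>0}\ \sup_{x\in B_R}d(H(\lambda x),\tilde H(x))/r.\]
By Proposition~\ref{th:defs} one sequence $(\gamma_j)$ represents both monopoles. Let $P_j(z)$ act by $\exp(2^j)$ on $\gamma_j(z)$ and by $\exp(-2^j)$ on the orthogonal line. By (\ref{eq:rep}), outside sets of measure tending to zero, both $g(r_jz)P_j$ and $\tilde g(\tilde r_jz)P_j$ have norm $\exp o(2^j)$. They have determinant one, so the same is true of their inverses. The distance $d(H(r_jz),\tilde H(\tilde r_jz))$ is $O(2^j)$ everywhere, and therefore its mean is $o(2^j)$. Subharmonicity gives $X(\tilde r_j/2)=o(2^j/\tilde r_j)$, that is,
\begin{equation}\label{eq:X}
X(R)=o(\tilde M(R)).
\end{equation}

Fix $\theta\leq1/4$ with $C\theta\leq1/8$ in Lemma~\ref{th:excess}. We claim that $X(\theta R)\leq X(R)/2$ for all large $R$. Suppose this fails for $R_i\to\infty$, so that $X(R_i)>0$. Choose $\mu_i$ attaining the infimum in $X(R_i)$ within a factor of two, and put
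\[ H_i(x)=H(\mu_iR_ix),\qquad\tilde H_i(x)=\tilde H(R_ix),\qquad a_i=\tilde u(R_i).\]
Then $0<e_i\leq2R_iX(R_i)=o(a_i)$ and $|u(\mu_iR_i)-a_i|\leq e_i$. So both sequences are linear with slopes $a_i$. Lemma~\ref{th:excess} gives $X(\theta R_i)\leq(1/4+o(1))X(R_i)$, a contradiction.

By the claim and (\ref{eq:X}), $X(R)\leq2^{-k}\tilde M(\theta^{-k}R)$ for large $R$ and all $k$. The right side tends to zero as $k\to\infty$, because the monopole is slow. So $X=0$.

Fix a large $R$. Along a minimising sequence $u(\lambda R)\to\tilde u(R)$. Since $u$ is strictly increasing where it is positive, the sequence converges to the unique $\lambda$ with $u(\lambda R)=\tilde u(R)$, and $H(\lambda x)=\tilde H(x)$ on $B_R$. By its uniqueness, this $\lambda$ is the same for all larger $R$.
\end{proof}

Proposition~\ref{th:defs}, Corollary~\ref{th:exists} and Proposition~\ref{th:uniqs} prove Theorem~\ref{th:slow}.

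\section{Monopoles of polynomial growth}

We now prove Theorem~\ref{th:mero}. Let $\ell\in\cg$. By Lemma~\ref{th:field} there is a rapid sequence $\gamma_j\sim\ell$. Shift it so that $c\geq\max(c_0,4)$, both in $\gamma_j\sim\ell$ and in $m(\gamma_j,\gamma_{j+1})\geq c2^j$.

The proof of Corollary~\ref{th:exists} gives a slow monopole represented by $(\gamma_j)$, and slow monopoles have polynomial growth. By Lemma~\ref{th:b}(b), (\ref{eq:rep}) holds with $\ell$ in place of $\gamma_j$. On $[r_{j-1},r_j]$ the function $\log|g\ell|$ varies by at most $(1/2+o(1))2^j$. So $|g(rz)\ell|\to0$ in measure, and $\ell$ is the Jarvis map. This proves existence. Uniqueness follows from Theorem~\ref{th:slow} and the next proposition.

\begin{proposition}\label{th:poly}
A monopole of polynomial growth with Jarvis map $\ell$ is slow and is represented by $(\gamma_j)$.
\end{proposition}
\begin{proof}
The existence of a Jarvis map implies $\Phi\not\equiv0$. By Proposition~\ref{th:down} it is enough to show that $\liminf\delta_j=0$. We do this at radii chosen like the P\'olya peaks of value distribution theory.

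Choose $P$ with $u(r)/r^P\to0$, and let $R_i$ maximise this ratio on $[i,\infty)$. Put $g_i(x)=g(R_ix)$ and $a_i=u(R_i)$. Then $u_i(r)\leq a_ir^P$ for $r\geq1$. By (\ref{eq:poisson}) and Lemma~\ref{th:basic}(c), $\sigma_i/(a_ir)$ and $\|\phi_i\|/a_i$ are uniformly bounded on bounded sets.

Put $\gamma^i=\gamma_{j(i)}$, where $2^{j(i)}/a_i\to\infty$ so slowly that $n_i=\deg\gamma^i=o(a_i)$. Lift $\gamma^i$ to a section $p_i$ of $\bc^2\otimes\co(n_i)$ with $\av\log|p_i|=0$, and put
\[ s_i=g_ip_i,\qquad w_i=\frac{\log|s_i|}{a_ir},\qquad h_i=\frac{|(\phi_is_i)^\perp|}{|s_i|}.\]
By (\ref{eq:green}), $a_i^{-1}\log|p_i|\to0$ in $L^1(S^2)$. By Lemma~\ref{th:basic}(a),
\begin{equation}\label{eq:final}
a_iL(rw_i)\geq2h_i^2-n_i/(2r^2).
\end{equation}
So $w_i-n_i\log r/(2a_ir)$ is subharmonic, and a subsequence of the $w_i$ converges in $W^{1,1}_{\rm loc}(\br^3-0)$ to a subharmonic function $w$. It is bounded near the origin and so extends to $\br^3$. On each sphere $|g_i\ell|\to0$ and $\chi(\ell,\gamma^i)e^{2\sigma_i}\to0$ in measure. Hence $w\leq0$ by Lemma~\ref{th:b}(b). Write $\sup w=-\mu$, with $\mu\geq0$.

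Integrating (\ref{eq:final}) against a cut-off function shows that $\int h_i^2=O(a_i)$ on compact subsets of $\br^3-0$. For a traceless Hermitian $2\times2$ matrix $|\phi s|=\|\phi\||s|$, so
\[ \|\phi_i\|^2=(\partial_r\log|s_i|)^2+h_i^2.\]
Therefore $\|\phi_i\|/a_i$ converges in $L^1_{\rm loc}$ to $\psi=|\partial_r(rw)|$, which must be subharmonic on $\br^3$.

Since $w$ is subharmonic and bounded above, $w(tx)\to-\mu$ in $L^1_{\rm loc}$ as $t\to\infty$, and hence in $W^{1,1}_{\rm loc}$. So $\psi(tx)\to\mu$ in $L^1_{\rm loc}$, and the mean value inequality gives $\psi\leq\mu$. By Hartogs' lemma $M_i(r)\leq(\mu+o(1))a_i$. Consequently
\[ -\log|g_i\gamma^i|\leq\sigma_i\leq(\mu+o(1))a_ir.\]
As $w\leq-\mu$, this forces $w=-\mu$ and $\sigma_i/a_i\to\mu r$ in $L^1_{\rm loc}$. The functions $u_i/a_i$ and $b(\gamma^i,R_ir)/a_i$ are uniformly Lipschitz on bounded intervals, so they converge locally uniformly to $\mu r$ and $-\mu r$. The normalisation $u_i(1)=a_i$ gives $\mu=1$.

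Choose $k=k(i)$ with $2^k\leq a_i<2^{k+1}$, so that $R_i/2\leq r_k\leq R_i$. On $S_{r_k}$ we have $\sigma\leq(1+o(1))2^k$, and $2^{-k}\log|g\gamma^i|\to-1$ in measure. Both $\gamma^i$ and $\gamma_k$ are within $\exp(-4\cdot2^k)$ of $\ell$ outside sets of measure tending to zero. Lemma~\ref{th:b}(b) now gives $\delta_{k(i)}\to0$.
\end{proof}

It remains to prove the last statement of Theorem~\ref{th:mero}. If the Higgs field is bounded, then by (\ref{eq:track}) the Jarvis map is the lowest eigenline of $f$, which lies in $\bp^1(\cb)$. Conversely, for $\ell\in\bp^1(\cb)$ Theorem~\ref{th:bounded} gives a monopole with bounded Higgs field and Jarvis map $\ell$. By uniqueness every such monopole of polynomial growth is a dilation of this one. This completes the proof of Theorem~\ref{th:mero}.

\medskip
\noindent{\em Notes.}
\begin{enumerate}
\item[1.] For rational $\ell$, Theorem~\ref{th:mero} and Corollary~\ref{th:energy} give a Liouville theorem: a monopole of polynomial growth with a rational Jarvis map has finite energy.

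\item[2.] Uniqueness needs a growth condition. Any harmonic function $h$ gives a monopole with $\phi={\rm diag}(h,-h)$. Take $h=-1+{\rm Re}\,E(x_1+ix_2)$, where $E$ is a non-constant entire function tending to zero outside a half-strip. The Jarvis map is the same constant as for $h=-1$.

\item[3.] Uniqueness also fails outside $\cg$. The functions $h=x_3$ and $h=x_3+1$ give monopoles of linear growth which are not related by a dilation. They have the same Jarvis map, which is constant on each open hemisphere.
\end{enumerate}

\end{document}
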